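# Hidden symmetries and smooth naked singularities for Einstein equations with massless scalar fields and in Kaluza–Klein vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct asymptotically flat $C^\infty$ initial data for the (3+1)-dimensional Einstein equations with finitely many free massless scalar fields whose maximal development has an incomplete future null infinity. The solutions lift to naked singularities arising from $C^\infty$ data for the Einstein vacuum equations with toroidal extra dimensions. The earlier rigorous examples for massless scalar fields and for vacuum have data of low Hölder regularity. The construction is a two-step Lie reduction whose second step uses hidden symmetries. The reduced system is solved by a topological matching argument, without computer assistance.

## 1. Introduction

A system obtained by Lie reduction may have symmetries that are not induced by symmetries of the original system. In their study of the dispersionless Nizhnik equation, Vinnichenko, Boyko and Popovych [19] organize the reduction procedure around such hidden symmetries: a second reduction gives something new only if it involves them. We apply this principle to the formation of naked singularities for the system

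$$
\operatorname{Ric}(g)=2\sum_{a=1}^d d\Phi_a\otimes d\Phi_a,\qquad \Box_g\Phi_a=0 \tag{1}
$$

in dimension 3+1, which is itself a reduction of the vacuum equations in dimension $4+d$.

As in [8, 17], data are posed on a complete outgoing null cone $\mathcal C$ with a regular vertex. Consider the ingoing null geodesics normal to the spheres of $\mathcal C$, normalized to have scalar product $-1$ with a fixed affine generator of $\mathcal C$. Future null infinity is called *incomplete* if their affine lengths in the maximal development stay bounded as the spheres recede to infinity. This is the definition of a naked singularity.

Christodoulou [8] constructed naked singularities for (1) with $d=1$ and later proved their instability [9]. His scalar field is only $C^{1,\alpha}$, with $\al<1/2$ understood as $\alpha<1/2$, across the past light cone of the singularity. An and Zhang [2] obtained higher-dimensional vacuum examples by lifting self-similar scalar field solutions. Rodnianski and Shlapentokh-Rothman [17, 18] constructed vacuum examples in dimension 3+1, again of low regularity across that cone. These works leave open whether naked singularities can form from smooth data for free fields or in vacuum.

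Numerical evidence for a positive answer is due to Choptuik [5] and, for a complex field, to Hirschmann and Eardley [12]. Reiterer and Trubowitz [16] gave a computer-assisted construction of Choptuik's solution, which extends only slightly beyond the past light cone. Cicortas and Kehle [10] constructed discretely self-similar exterior regions. Smooth self-similar singularities are known for perfect fluids [11] and for sphere-valued wave maps [3], but those matter fields become singular even without gravity. As far as we know, the following are the first smooth examples for free massless fields and for vacuum.

**Theorem 1.** *There is $d_0$ such that for every $d\ge d_0$ the system (1) has a $C^\infty$ solution $(\mathcal M,g,\Phi)$, with $g$ spherically symmetric, which has the following properties.*

1. *It is the maximal future development of $C^\infty$ data on a complete cone $\mathcal C$ with a regular vertex. The restriction $\Phi|_{\mathcal C}$ has compact support, so the data are Schwarzschild data outside a compact set.*
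2. *No sphere of symmetry is trapped, $\Phi$ is bounded, and the scalar curvature is unbounded.*
3. *Future null infinity is incomplete.*

**Theorem 2.** *For $d\ge d_0$ there are $C^\infty$ vacuum data on $\mathcal C\times\mathbb T^d$ with the following properties. Outside a compact set they are the data of the product of a Schwarzschild metric and a flat torus. Their maximal development has unbounded curvature and an incomplete future null infinity.*

The solution is a thin self-gravitating shell of waves with large angular momentum, a geon in the sense of Wheeler [20] and Brill and Hartle [4]. Wheeler observed that geons leak by tunneling. Scale invariance suggests that the rate of mass loss is constant, so that the shell shrinks to a point in finite time. We prove that this happens for an exact solution. The ansatz combines the phase rotation of [12] with the multiplets of spherical harmonics used numerically in [1, 15].

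In Section 2 we derive the reduced system. Its solutions that are regular at the center and at the past light cone are studied in Sections 3 and 4, respectively, and are matched in Section 5. The theorems are proved in Section 6, and Section 7 discusses their scope.

## 2. Hidden symmetries and reduced systems

Metrics on $\mathcal M\times\mathbb T^d$ that are invariant under the shifts and reflections of the coordinates $x_a$ of the torus have the form

$$
\hat g=e^{-\Sigma}g+\sum_a e^{2\lambda_a}dx_a^2,\qquad \Sigma=\sum_a\lambda_a. \tag{2}
$$

By the standard Kaluza–Klein formulas, $\hat g$ is Ricci flat if and only if $\Box_g\lambda_a=0$ and $\operatorname{Ric}(g)=\sum d\lambda_a^2+\frac12d\Sigma^2$. The substitution $\lambda=T\Phi$, where $T$ is the positive matrix with $(T^2)_{ab}=2\delta_{ab}-2/(d+2)$, gives (1).

Shifts of $\Phi$ are induced by local rescalings of the $x_a$, and combining them with a homothety gives the ansatz of [8]. In contrast, one-parameter groups of rotations of $\Phi$ are hidden symmetries. We combine them both with the spatial rotations and with a homothety.

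Let $\ell$ be a large integer and $L=\ell(\ell+1)$. Let $Y\colon S^2\to\mathbb R^{2\ell+1}$ consist of an orthogonal basis of real spherical harmonics of degree $\ell$, with equal norms chosen so that $|Y|=1$. Then $dY\cdot dY=\frac L2d\Omega^2$. Put

$$
g=g_2+r^2d\Omega^2,\qquad \Phi=\phi Y\in\mathbb C^{2\ell+1}=\mathbb R^{4\ell+2},
$$

where $g_2$, $r$ and the complex function $\phi$ live on a surface. In terms of $g_2$, the system (1) gives

$$
\tfrac12\Box r^2=1-L|\phi|^2,\qquad \nabla^i(r^2\nabla_i\phi)=L\phi,\qquad \nabla^2r(X,X)=-r|X\phi|^2\ \text{ for null }X. \tag{3}
$$

Conversely, suppose that the first two equations hold and that the third holds along the level curves of a null coordinate $u$. Then the difference of the two sides of the Einstein equation is $e_1g_2+e_2du^2$, and the contracted Bianchi identity reads

$$
\operatorname{div}_g(e_2\nabla u)\,du+2e_1r^{-1}dr=0. \tag{4}
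$$

In particular, (3) implies (1) wherever $dr\ne0$. We write the self-similar ansatz in two charts. It depends on a parameter $\varepsilon=1/\omega>0$.

**The first chart.** Put

$$
g_2=e^{-2\varepsilon\tau}N(y)^2(-d\tau^2+dy^2),\qquad r=e^{-\varepsilon\tau}R(y),\qquad \phi=e^{-i\tau}F(y),
$$

and $h=R'/R$, $n=N'/N$, $V=N^2/R^2$. Then (3) is equivalent to

$$
F''+2hF'=(LV-1+2i\varepsilon)F, \tag{5}
$$

$$
(RR')'=2\varepsilon^2R^2+N^2-LV\sigma,\qquad (R^2n)'=2\sigma,\qquad \sigma=R^2|F|^2, \tag{6}
$$

together with the constraints

$$
\operatorname{Im}(\bar FF')=\varepsilon n,\qquad h^2+2hn-\varepsilon^2=V(1-L|F|^2)+|F'|^2+|F|^2. \tag{7}
$$

Here the second equation of (6) follows from (5) and the first constraint. Let $I_1$ and $I_2$ be the differences of the two sides in (7). Equations (5) and (6) give $(R^2I_1)'=0$ and $I_2'=-4hI_2-4\varepsilon I_1$. Hence (7) holds for every solution of (5), (6) with a regular center.

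**The second chart.** Following [7], write $g_2=-Wb^2du^2-2Wb\,du\,dr$ and put

$$
\psi=\partial_r(r\phi),\qquad \theta=\psi-\phi,\qquad K=W(1-L|\phi|^2)-1.
$$

The equations (3), except for the one with ingoing $X$, become

$$
r\,\partial_rb=Kb,\qquad r\,\partial_rW=W(|\theta|^2-K),\qquad \partial_u\psi-\frac b2\partial_r\psi=\frac b{2r}(K\theta-LW\phi). \tag{8}
$$

For $u<0$, take $s=\log(r/|u|)$, $\phi=|u|^{i\omega}f(s)$, $W=W(s)$ and $b=2\gamma(s)e^s$, and put $\beta=1-\gamma$. We keep the letters $\psi=f+f_s$ and $\theta=f_s$ for the profiles. Then (8) reduces to

$$
\beta_s=\gamma(1-K),\qquad W_s=W(|\theta|^2-K),\qquad f_s=\psi-f,
$$
$$
\beta\psi_s=(i\omega+\gamma K)\psi-\gamma(K+LW)f, \tag{9}
$$

and the remaining equation of (3) reduces to

$$
K=\beta|\theta|^2+\gamma|\zeta|^2,\qquad \zeta:=(i\omega f-\beta\theta)/\gamma. \tag{10}
$$

From (9) we get

$$
\zeta_s=-K\zeta-\theta+LWf,\qquad \beta\theta_s=i\omega\theta+\gamma(K\theta+\zeta-LWf).
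$$

Therefore the difference $I$ of the two sides of (10) satisfies $I_s=-(1+K)I$, and it suffices to impose (10) at one point.

Where $\beta<0$, equivalently $h>\varepsilon$, the two charts are related by

$$
|u|=e^{\varepsilon(y-\tau)},\quad e^s=Re^{-\varepsilon y},\quad F=e^{iy}f,\quad h=\varepsilon(1-2\beta),\quad V=W(h^2-\varepsilon^2). \tag{11}
$$

The level $\beta=0$ will be the past light cone of the singularity.

At the singular points $y=0$ and $\beta=0$ we use the Briot–Bouquet theorem [13] in the following form. Let $z\,dZ/dz=\mathcal G(z,Z)$ be an analytic system with $\mathcal G(0,Z_0)=0$, and suppose that $\mathcal G_Z(0,Z_0)$ has no positive integer eigenvalue. Then there is a unique analytic solution with $Z(0)=Z_0$. It depends analytically on parameters on which $\mathcal G$ and $Z_0$ depend analytically.

From now on $0<\varepsilon\le\ell^{-10}$. The symbol $o(1)$ refers to $\ell\to\infty$ and is uniform in the other parameters.

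## 3. Solutions regular at the center

Put $\Gamma=L^{1/3}$, $y=\sqrt L\,e^{\xi/\Gamma}$ and $A(\xi)=j_\ell(y)/j_\ell(\sqrt L)$, where $j_\ell$ is the spherical Bessel function. Then

$$
A_{\xi\xi}+\Gamma^{-1}A_\xi=\Gamma(1-e^{2\xi/\Gamma})A.
$$

By [14, §10.19(iii)], $A$ converges locally uniformly to $A_\infty(\xi)=\operatorname{Ai}(-2^{1/3}\xi)/\operatorname{Ai}(0)$. By the equation, the derivatives converge as well. The quotient $A_\xi/A$ tends to $\ell/\Gamma$ at $-\infty$, and its Riccati equation shows that, for large $\ell$,

$$
1\le A_\xi/A\le\ell/\Gamma\qquad\text{for }\xi\le-2. \tag{12}
$$

For $a>0$, the system (5), (6) has a unique solution such that $R/y$, $N$ and $F/y^\ell$ are analytic in $y^2$ near $0$ and

$$
R/y\to1,\qquad N\to1,\qquad F\sim aA/\Gamma\qquad(y\to0).
$$

Indeed, the Briot–Bouquet theorem applies with $z=y^2$. The linearization is triangular, with exponents $0,-1$ for $N$, $-1,-2$ for $R^2/y^2$, and $0,-2\ell-1$ for $F/y^\ell$, in terms of $y$. We call this the *central solution*. Its metric and field are analytic at $r=0$, since $y^\ell Y$ is a polynomial in Cartesian coordinates.

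In the variables $U=\Gamma F$, $k=yh$, $\nu=yn$ and $\chi=\Gamma(y^2V-1)$, the system reads

$$
\begin{aligned}
&U_{\xi\xi}+\Gamma^{-1}(2k-1)U_\xi=\big(\chi+\Gamma-\Gamma(1-2i\varepsilon)e^{2\xi/\Gamma}\big)U,\\
&k_\xi=\Gamma^{-1}(k-2k^2+2\varepsilon^2y^2)+(1+\chi/\Gamma)(\Gamma^{-1}-|U|^2),\\
&\nu_\xi=\Gamma^{-1}(1-2k)\nu+2e^{2\xi/\Gamma}|U|^2,\\
&\chi_\xi=2(1+\nu-k)(1+\chi/\Gamma).
\end{aligned} \tag{13}
$$

With $Q=\chi-2\xi$, the limit problem for $\ell\to\infty$ is

$$
U_{\xi\xi}=QU,\qquad Q_{\xi\xi}=6U^2,\qquad Q_\xi=4-6k,\qquad \nu=2(1-k), \tag{14}
$$

where $U\sim aA_\infty$, $\chi\to0$ and $k\to1$ at $-\infty$. This is a form of Wheeler's geon equations [20], and also the one-dimensional Schrödinger–Newton system [6].

More precisely, we define the solution $U_a=aA_\infty w$ of (14) by the integral equations

$$
w=1+\int_{-\infty}^\xi A_\infty^{-2}\int_{-\infty}A_\infty^2\chi w,\qquad \chi=6a^2\int_{-\infty}^\xi\int_{-\infty}A_\infty^2|w|^2. \tag{15}
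$$

They define a contraction on $\{|w|\le2\}$ over a half-line $\xi\le-X$, locally uniformly in $a$. The solution is therefore unique, real and continuous in $a$. We continue it by (14). It has the first integral

$$
U_\xi^2-QU^2+Q_\xi^2/12=1/3.
$$

**Lemma 3.** *There are $\xi_1$ and $0<a_-<a_+$ such that for $a\in[a_-,a_+]$ the solution of (14) exists up to $\xi_1$ and satisfies there*

$$
0<U<\tfrac1{10},\qquad Q>5,\qquad |k-\tfrac13|<\tfrac1{50}.
$$

*Moreover, at $\xi_1$ we have $U_\xi>0$ if $a=a_+$, and $U_\xi<-(Q+10)U$ if $a=a_-$.*

*Proof.* Let $\mathcal Z$ be the set of $a$ for which $U_a$ has a zero. Let $\mathcal T$ be the set of $a$ for which $U_a$ is positive up to a point where $Q,Q_\xi,U_\xi>0$. These inequalities persist afterwards, so $\mathcal Z$ and $\mathcal T$ are open and disjoint.

Let $a\notin\mathcal Z\cup\mathcal T$. We claim that the convex function $Q$ is eventually positive and increasing. If the solution blows up at a finite point, then $Q\to+\infty$ there and the claim holds. If it is global and $Q_\xi\le0$ throughout, then $U\in L^2$. This is impossible, because $U$ increases if $Q\ge0$ everywhere and oscillates otherwise. The claim follows.

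Since $a\notin\mathcal T$, eventually $U_\xi\le0$. Thus the solution is global, $Q\to\infty$, and $U$ and $U_\xi$ decay exponentially. The first integral then gives $Q_\xi\to2$, that is, $k\to\frac13$.

Small $a$ belong to $\mathcal Z$, since $A_\infty$ changes sign. For $\xi\le0$ we have $Q>0$, $U\ge aA_\infty$ and $U_\xi>0$, so large $a$ belong to $\mathcal T$.

Next let $a>\tilde a$. As long as $U_a>U_{\tilde a}>0$, we have $Q_a>Q_{\tilde a}$. The Wronskian $U_{\tilde a}\partial_\xi U_a-U_a\partial_\xi U_{\tilde a}$ is then positive and increasing, which preserves $U_a>U_{\tilde a}$. Hence $U_\xi/U$ is strictly increasing in $a$ while $U>0$, and at most one solution is positive and decaying. Consequently $\mathcal Z=(0,a_0)$ and $\mathcal T=(a_0,\infty)$ for some $a_0$.

Choose $\xi_0$ and $a_1<a_0<a_2$ such that for $a\in[a_1,a_2]$ we have $U>0$ up to $\xi_0$ and

$$
U<\tfrac1{100},\qquad Q>5,\qquad |k-\tfrac13|<\tfrac1{100}\qquad\text{at }\xi_0.
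$$

Then $Q$ increases for $\xi\ge\xi_0$. Take $\xi_1>\xi_0$ beyond the first zero of $U_{a_1}$ and beyond a point witnessing $a_2\in\mathcal T$. Let $\mathcal I\subset(a_1,a_2)$ be the maximal open interval around $a_0$ on which $U>0>U_\xi$ throughout $[\xi_0,\xi_1]$.

For $a\in\mathcal I$, comparison with $\cosh(\xi_1-\xi)$ gives $U\le\frac1{50}e^{\xi_0-\xi}$ on $[\xi_0,\xi_1]$. This yields the required bounds with a margin, and the solutions exist up to $\xi_1$ at the ends of $\mathcal I$. At each end exactly one of $U(\xi_1)$ and $U_\xi(\xi_1)$ vanishes. By monotonicity in $a$, $(U_\xi/U)(\xi_1)$ tends to $-\infty$ at the left end and to $0$ at the right end. Take $a_-$ and $a_+$ slightly to the right of these two ends. ∎

**Lemma 4.** *For large $\ell$ and $a\in[a_-,a_+]$, the central solution exists up to $y_1=\sqrt L\,e^{\xi_1/\Gamma}$. At $y_1$,*

$$
\big(N,\ R/\ell,\ \ell h,\ \ell n,\ \Gamma(LV-1),\ \Gamma F,\ \sqrt\Gamma F'/F\big)=\big(1,\ 1,\ k,\ 2(1-k),\ Q,\ U,\ U_\xi/U\big)+o(1),
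$$

*where the right-hand side is the solution of (14) at $\xi_1$.*

*Proof.* Write $\Gamma F=aAw$ and $\vartheta=A^2+\ell^{-4}e^{2\xi/\Gamma}$. Consider an initial part of the half-line $\xi\le-2$ on which

$$
|w|+|w_\xi|\le2,\qquad \tfrac12\le R/y\le2,\qquad N\le2.
$$

By (12), $\int_0^yA^2y^{j}\,dy\le A^2y^{j+1}/(2\Gamma)$ for $j\ge-1$. Integration of (6) gives successively

$$
\nu=O(A^2),\quad \log N=O(A^2/\Gamma),\quad RR'=y(1+O(\vartheta)),\quad R^2=y^2(1+O(\vartheta/\Gamma)).
$$

Thus $k-1$ and $\chi$ are $O(\vartheta)$. The first equation of (13) becomes

$$
(e^{\xi/\Gamma}A^2w_\xi)_\xi=e^{\xi/\Gamma}A^2\Big[(\chi+2i\varepsilon\Gamma e^{2\xi/\Gamma})w-\frac{2(k-1)}\Gamma\Big(\frac{A_\xi}Aw+w_\xi\Big)\Big].
$$

By (12), the bracket is $O(\vartheta)$. Hence $w_\xi=O(\vartheta)$ and $w-1=O(A^2+\ell^{-3})$.

Since $A\le Ce^\xi$ for $\xi\le-2$, these estimates improve the assumptions on a half-line $\xi\le-X$ independent of $\ell$. They therefore hold on all of it. They also show that every subsequential limit as $\ell\to\infty$ solves (15). Uniqueness for (15) gives convergence at $\xi=-X$, and continuous dependence for (13) on $[-X,\xi_1]$ completes the proof. ∎

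## 4. Solutions analytic at the light cone

**Lemma 5.** *Fix $B\ge2$ and $0<\mu_-<\mu_+$. For large $\ell$ and $\mu\in[\mu_-,\mu_+]$, the system (9), (10) has an analytic solution on an interval $[s_0,\infty)$, $s_0<0$, such that $\beta$ has the sign of $s$ and the following holds.*

1. *For $s\ge0$ we have $1<W\le\frac{11}{10}$, $|K|\le\frac1{10}$ and $|f|+|\psi|\le\ell^{-5}$.*
2. *In the variables of the first chart, $V=B^2\varepsilon^2$ at $s_0$. The values $q_+=F'/F$ and $n_+=n$ at $s_0$ depend continuously on $(\varepsilon,\mu)$, and*
$$
q_+=i+o(1),\qquad \tfrac15\mu\le\frac{n_+}{B^2\ell\varepsilon^2}\le\mu.
$$

*Proof.* In this proof constants may depend on $B$ and $\mu_\pm$. Put $\kappa^2=\mu\ell\varepsilon$. At $s=\beta=0$ prescribe

$$
f_*=\varepsilon\kappa,\qquad W_*=\frac{1+\kappa^2}{1-Lf_*^2},\qquad \psi_*=\frac{\kappa^2+LW_*}{\kappa^2+i\omega}f_*.
$$

Then $K_*=\kappa^2$, and (10) holds there. With $\beta$ as the independent variable, (9) is a real Briot–Bouquet system for $(W,f,\psi)$. Its eigenvalues are $0$ and $(\kappa^2\pm i\omega)/(1-\kappa^2)$. This gives an analytic local solution, continuous in the parameters, and (10) propagates.

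Continue the solution in both directions as long as $\beta\ge-B$ and

$$
|K|\le\tfrac1{10},\qquad |f|\le\varepsilon^{3/4}\kappa,\qquad |\theta|\le\varepsilon^{1/2}\kappa. \tag{16}
$$

On this interval $\gamma=\exp\int_0^s(K-1)$. Thus $\beta$ has the sign of $s$, and $s$ is bounded below. The identity

$$
(1-W^{-1})_s=-(1-W^{-1})+L|f|^2+W^{-1}|\theta|^2
$$

gives $W>1$ and $K=\kappa^2(e^{-s}+o(1))$. The constraint (10) now yields

$$
\omega|f|=\kappa\big(\sqrt{\gamma e^{-s}}+o(1)\big). \tag{17}
$$

In particular $|f|\le C\varepsilon\kappa$, so the first two bounds in (16) improve. Moreover,

$$
|f-f_*|\le\min(C\varepsilon\kappa,\ \varepsilon^{1/2}\kappa|s|)\le C\varepsilon^{3/4}\kappa|s|^{1/2}.
$$

Put $\Delta=|\psi-\psi_*|$, and subtract from the last equation of (9) its value at $s=0$. The term with $i\omega$ does not change the modulus, and $\gamma$, $K$, $W$ are uniformly Lipschitz. Hence

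$$
\beta\frac{d\Delta}{d\beta}\le\frac14\Delta+CL\varepsilon^{3/4}\kappa|\beta|^{1/2}\qquad\text{for }-B\le\beta\le\tfrac12.
$$

Since $\Delta=O(|\beta|)$ at $0$, integrating $|\beta|^{-1/4}\Delta$ gives $|\psi|\le CL\varepsilon^{3/4}\kappa$ in this range. For $\beta\ge\frac12$ we have $|\psi|_s\le C\gamma(|\psi|+L|f|)$ and $\gamma\le e^{-s/2}$, so the same bound holds there. As $L\varepsilon^{1/4}\to0$, the third bound in (16) improves as well. The solution therefore extends from $\beta=-B$ to $s=\infty$, and the first assertion follows.

By (11), $V=-4\varepsilon^2W\beta\gamma$, where $W=1+o(1)$ in $C^1$. Thus $V$ takes the value $B^2\varepsilon^2$ transversally, at a unique $s_0<0$. There $\gamma=\frac12(1+\sqrt{1+B^2})+o(1)$ and $e^{-s}=\gamma+o(1)$. By (7), (11), (16) and (17),

$$
q_+=i+(h-\varepsilon)\theta/f=i+O(\varepsilon^{1/2}),\qquad n_+=\omega|f|^2\operatorname{Im}q_+=(1+o(1))\gamma^2\mu\ell\varepsilon^2.
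$$

This proves the second assertion. ∎

## 5. Matching of the two families

In this section $c$ and $C$ denote positive constants independent of $B$, $\ell$, $a$, $\varepsilon$ and $\mu$. We first take $B$ large, and then $\ell$ large depending on $B$.

For most parameter values the central solution grows exponentially beyond $y_1$. To control the metric for all of them, we continue it by a modified system. For $y\ge y_1$ we keep (5) and replace $\sigma$ in (6) by

$$
\sigma=\min\big(R^2|F|^2,\ E(y)\big),\qquad E(y)=\frac\Gamma{25}e^{-2(y-y_1)/\sqrt\Gamma}+\frac1{y^2}+\sqrt B\,\ell\varepsilon. \tag{18}
$$

The modification will turn out to be inactive for the matched solution. Put $m=R^2n$, $p=RR'$ and $y_2=y_1+\ell/10$.

**Lemma 6.** *The modified solution exists up to a first point $y_5\le C/(B\varepsilon)$ at which $V=B^2\varepsilon^2$. This point depends continuously on $(a,\varepsilon)$. On $[y_1,y_5]$,*

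$$
\ell\le m\le2\ell,\qquad 1\le N\le C,\qquad cy\le R\le Cy,\qquad cy\le p\le Cy.
$$

*On $[y_1,y_2]$ we have $R^2\le1.11\,\ell^2$, $1\le\ell V'/V\le3$ and $LV-1\ge4/\Gamma$.*

*There are points $y_2<y_3<y_4\le C\ell$ such that $LV\ge1$ on $[y_1,y_3]$, $LV\le1$ and $V'<0$ on $[y_3,y_5]$, and $LV\le\frac12$ on $[y_4,y_5]$. On $[y_2,y_5]$ we have $|R''/R|\le Cy^{-2}$.*

*Proof.* We have $\int_{y_1}^{y_2}E\,dy=(\frac1{50}+o(1))\ell$. Start from the values given by Lemmas 3 and 4, and assume that $LV\le2$ and $R\le2\ell$. On $[y_1,y_2]$, equations (6) give successively

$$
1.25\le m/\ell\le1.45,\qquad p\ge\ell/4,\qquad R^2\ge0.99\,\ell^2,
$$
$$
N^2\le1.4,\qquad p\le\ell/2,\qquad R^2\le1.11\,\ell^2.
$$

These bounds improve the assumption. Since $V'/V=2(m-p)/R^2$, they prove the assertions on $[y_1,y_2]$.

For $y\ge y_2$ we have $\sigma\le2\ell^{-2}$. Hence $p'\ge\frac12$, and so $p\ge cy$ and $R\ge cy$. While $m\le2\ell$ and $y\le1/\varepsilon$, the equation $(\log N)'=m/R^2$ gives $N\le C$. The inequality $(R^2)''\le4\varepsilon^2R^2+C$ then gives $R,p\le Cy$.

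Thus $c\le y^2V\le C$, and $V$ reaches $B^2\varepsilon^2$ before $y=C/(B\varepsilon)$. Up to that point

$$
m\le1.45\,\ell+o(1)+C\ell/\sqrt B<2\ell,
$$

which closes the argument. The bound on $R''/R=(p'-p^2/R^2)/R^2$ follows.

Finally, $m-p$ is positive on $[y_1,y_2]$ and has negative derivative afterwards. So $V$ first increases and then decreases. This gives $y_3$, $y_4$ and the continuity of $y_5$. ∎

At $y_5$ we have $n=mV/N^2$, which lies between $cB^2\ell\varepsilon^2$ and $CB^2\ell\varepsilon^2$. By Lemma 5 we can fix $\mu_\pm$ such that

$$
n_+<n(y_5)\ \text{ for }\mu=\mu_-,\qquad n_+>n(y_5)\ \text{ for }\mu=\mu_+. \tag{19}
$$

Let $G$ solve the linear equation (5), with the coefficients from Lemma 6 and with $RG=1$, $G'/G=q_+$ at $y_5$. Put

$$
\Lambda=|G(y_1)|,\qquad \eta=3\exp\big(-\ell/(20\sqrt\Gamma)\big).
$$

Note that $\eta$ decays faster than any power of $\ell$.

**Lemma 7.** *We have $\Lambda>0$ and*

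$$
|G|\le\Lambda\big(e^{-(y-y_1)/\sqrt\Gamma}+\eta\big)+C\ \text{ on }[y_1,y_4],\qquad R|G|\le C\ \text{ on }[y_4,y_5]. \tag{20}
$$

*The number $q_{\rm out}=(G'/G)(y_1)$ satisfies*

$$
-(Q(\xi_1)+5)\le\sqrt\Gamma\operatorname{Re}q_{\rm out}\le0,\qquad \operatorname{Im}q_{\rm out}\le C\eta^2.
$$

*For each fixed large $\ell$ there is $c_\ell>0$ such that $\operatorname{Im}q_{\rm out}\ge c_\ell$ for all sufficiently small $\varepsilon$, uniformly in $a$ and $\mu$.*

*Proof.* The function $\Psi=RG$ solves $\Psi''=(LV-1+2i\varepsilon+R''/R)\Psi$. On $[y_3,y_5]$ put

$$
\mathcal E=|\Psi'|^2+(1-LV+y^{-2})|\Psi|^2.
$$

Since $V'<0$ there,

$$
\mathcal E'\ge-C(\varepsilon+y^{-2})|\Psi||\Psi'|-2y^{-3}|\Psi|^2.
$$

On $[y_4,y_5]$ the right-hand side is at least $-C(\varepsilon+y^{-2})\mathcal E$. On $[y_3,y_4]$ it is at least $-C\mathcal E/y$, because $|\Psi|\le y\sqrt{\mathcal E}$. Hence $\mathcal E\le C\mathcal E(y_5)\le C$. This gives $R|G|\le C$ on $[y_4,y_5]$ and $|G|\le C$ on $[y_3,y_4]$.

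Wherever $G\ne0$, equation (5) implies $|G|''+2h|G|'\ge(LV-1)|G|$. The maximum principle therefore applies on $[y_1,y_3]$ and gives

$$
|G|\le\Lambda_1:=\max(\Lambda,|G(y_3)|).
$$

On $[y_1,y_2]$ the functions $e^{\pm y/\sqrt\Gamma}$ are supersolutions, so

$$
|G|\le\Lambda_1\big(e^{-(y-y_1)/\sqrt\Gamma}+e^{-(y_2-y)/\sqrt\Gamma}\big).
$$

Thus $|G|\le\eta\Lambda_1$ within distance $1$ of $\bar y=(y_1+y_2)/2$, and (5) gives $|G'(\bar y)|\le C\eta\Lambda_1$. By the maximum principle again, $|G|\le\eta\Lambda_1+C$ on $[\bar y,y_3]$.

The flux $J=R^2\operatorname{Im}(\bar GG')$ satisfies $J'=2\varepsilon R^2|G|^2$ and $J(y_5)=1+o(1)$. Therefore

$$
C\ell^2\eta^2\Lambda_1^2\ge J(\bar y)\ge1-o(1)-C/B-C\varepsilon\ell^3(1+\eta^2\Lambda_1^2).
$$

It follows that $\Lambda_1\ge c/(\ell\eta)$. Since $|G(y_3)|\le C$, we conclude that $\Lambda_1=\Lambda$, which proves (20).

Now $|G|$ attains its maximum over $[y_1,y_3]$ at $y_1$, so $\operatorname{Re}q_{\rm out}\le0$. On $[y_1,y_1+\sqrt\Gamma]$ we have

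$$
|G|\le\Lambda,\qquad \sqrt\Gamma h=o(1),\qquad \Gamma|LV-1+2i\varepsilon|\le Q(\xi_1)+4.
$$

Taylor's formula gives $\sqrt\Gamma|q_{\rm out}|\le2+\frac12(Q(\xi_1)+4)+o(1)$. Moreover,

$$
\operatorname{Im}q_{\rm out}=\frac{J(y_1)}{R(y_1)^2\Lambda^2}\le\frac{J(y_5)}{R(y_1)^2\Lambda^2}\le C\eta^2.
$$

For fixed $\ell$, Gronwall's inequality on $[y_1,y_4]$ bounds $\Lambda$ by a constant $\Lambda_\ell$ independent of $(a,\varepsilon,\mu)$. Then $J(y_1)\ge\frac12-C\varepsilon\ell^3\Lambda_\ell^2\ge\frac14$ for small $\varepsilon$. This proves the last assertion. ∎

**Proposition 8.** *For every sufficiently large $\ell$ there are $a$, $\varepsilon$ and $\mu$ such that the central solution continues to the solution of Lemma 5. The result is a real analytic solution of (1) on $\{u<0,\ r\ge0\}$ with bounded $\Phi$ and with $|\nabla r|^2>0$.*

*Proof.* Let $q_{\rm in}=(F'/F)(y_1)$. By Lemmas 3, 4 and 7, $\operatorname{Re}(q_{\rm in}-q_{\rm out})$ is negative for $a=a_-$ and positive for $a=a_+$.

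By (7) and Lemma 4, $\operatorname{Im}q_{\rm in}=\varepsilon n/|F|^2$ lies between $c\varepsilon\ell^{1/3}$ and $C\varepsilon\ell^{1/3}$. Hence $\operatorname{Im}(q_{\rm in}-q_{\rm out})$ is positive for $\varepsilon=\ell^{-10}$ and negative for a sufficiently small $\varepsilon=\varepsilon_-(\ell)>0$.

Together with (19), these are the hypotheses of the Poincaré–Miranda theorem on the box $[a_-,a_+]\times[\varepsilon_-,\ell^{-10}]\times[\mu_-,\mu_+]$. We obtain parameters for which

$$
q_{\rm in}=q_{\rm out},\qquad n(y_5)=n_+.
$$

For these parameters $F=tG$ on $[y_1,y_5]$, with a complex constant $t\ne0$ such that $|t|\Lambda=|F(y_1)|<1/(10\Gamma)$. The flux of $F$ at $y_1$ equals $\varepsilon m(y_1)$ by (7). Using (20), we get

$$
|t|^2J(y_5)=\varepsilon m(y_1)+2\varepsilon\int_{y_1}^{y_5}R^2|F|^2dy\le C\ell\varepsilon+C(\varepsilon\ell^3+B^{-1})|t|^2.
$$

Thus $|t|^2\le C\ell\varepsilon$. On $[y_4,y_5]$ it follows that $R^2|F|^2\le C\ell\varepsilon<\sqrt B\,\ell\varepsilon$. On $[y_1,y_4]$, the estimate (20) gives

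$$
R^2|F|^2\le\frac{R^2}{50\,\Gamma^2}e^{-2(y-y_1)/\sqrt\Gamma}+C\ell^2(\eta^2+\ell\varepsilon)<E(y).
$$

Here we used $R^2\le1.11\,\Gamma^3$ on $[y_1,y_2]$. Beyond $y_2$ the exponential is at most $\eta^2$.

So the modification (18) is inactive, and (5)–(7) hold on $(0,y_5]$. At $y_5$ the values of $V$, $n$ and $F'/F$ agree with those of the solution of Lemma 5 at $s_0$. The first constraint (7) shows that $|F|$ agrees. The second then shows that $h>0$ agrees. The two solutions therefore coincide after a shift of $y$, a common rescaling of $R$ and $N$, and a constant change of phase.

By (3), $r$ is a concave function of the affine parameter along outgoing rays. It increases at $y_5$, hence also before $y_5$. Thus $h>\varepsilon$ on $(0,y_5]$, the second chart covers the whole solution, and $|\nabla r|^2=1/W>0$. The bound on $\Phi$ follows from Lemma 5. ∎

For fixed small $y>0$ we have $|F'|>|F|$, so the scalar curvature

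$$
\frac2{r^2}\Big(\frac{|F'|^2-|F|^2}V+L|F|^2\Big) \tag{21}
$$

tends to $+\infty$ as $\tau\to\infty$.

## 6. Asymptotically flat solutions

*Proof of Theorem 1.* Fix $\ell$ as in Proposition 8 and put $d_0=4\ell+2$. For $d>d_0$ we add vanishing fields. Denote the self-similar field by $\phi_0$.

Let $\varsigma(r)\in[0,1]$ be smooth, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$, with $|\varsigma'|\le2$. For small $\delta>0$, prescribe $\phi=\varsigma\phi_0$ on $\mathcal C=\{u=-\delta\}$. By Lemma 5, $r^2|\psi|\le54\,\ell^{-5}$ on $\mathcal C\cap\{r\ge1\}$.

*Existence.* We solve (8) for $-\delta\le u<0$, $r\ge1$ by iteration, starting from $\psi=\partial_r(r\varsigma\phi_0)$. Given $\psi$, we find $\phi$, $W$ and $b$ by integration in $r$, with the self-similar values at $r=1$. The next $\psi$ solves the transport equation in (8) with this $b$ and this right-hand side. Backward characteristics move to larger $r$, so no boundary condition for $\psi$ is needed.

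Suppose that $r^2|\psi|\le100\,\ell^{-5}$. Then $r|\phi|+r|\theta|\le C\ell^{-5}$. The function $\mathsf m=r(1-W^{-1})$ satisfies

$$
\partial_r\mathsf m=L|\phi|^2+(1-\mathsf m/r)|\theta|^2,\qquad 0<\mathsf m(u,1)\le\tfrac1{10}.
$$

Hence $0<\mathsf m\le\frac12$, and

$$
1\le W\le2,\qquad |K|\le C/r,\qquad 0<b\le Cb(u,1)\le C|u|^{-1/10}.
$$

The next iterate therefore obeys $r^2|\psi|\le(54+CL\delta^{9/10})\ell^{-5}$. For small $\delta$ this is at most $100\,\ell^{-5}$, and $r$ decreases by at most $\frac12$ along each characteristic.

The functions $\phi$, $W$ and $b$ have one more $r$-derivative than $\psi$. So the equation for $\partial_r^j\psi$ is linear in the derivatives of order $j$, with coefficients controlled by lower orders. By induction on $j$ and Gronwall's inequality, $\sup_r r^2|\partial_r^j\psi|$ is bounded along the iteration on every interval $[-\delta,u_1]$ with $u_1<0$.

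In the norm $\sup_r r^2|\cdot|$, each difference of successive iterates is then bounded by a constant times the $u$-integral of the preceding one. The iterates thus converge to a smooth solution of (8).

By induction, all iterates agree with the self-similar solution on the inner side of the ingoing ray from $(u,r)=(-\delta,2)$. This region contains $1\le r\le\frac32$, so the two solutions glue smoothly. The identity (4) gives $e_1=0$ and $\partial_r(r^2e_2)=0$, hence $e_2=0$. We have obtained a smooth solution of (1) on

$$
\mathcal M=\{-\delta\le u<0,\ r\ge0\}.
$$

It has property 2 by Proposition 8, the bounds above and (21).

*Maximality.* Suppose that $\mathcal M$ is properly contained in a globally hyperbolic future development of $\mathcal C$. Then some future timelike curve in $\mathcal M$ ends at a point $P\notin\mathcal M$, whose causal past is compact. There are two cases.

- If $u$ stays away from $0$ along the curve, then $r$ is unbounded on it. Following ingoing rays backward, we see that the past of $P$ contains an unbounded part of $\mathcal C$, which is impossible.
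- If $u\to0$, then the past of $P$ contains the whole central line. It therefore contains the whole region $\beta<0$, because ingoing rays from this region reach the center. By (21), the curvature is unbounded there, which is again impossible.

*Incompleteness.* On $\mathcal C\cap\{r\ge3\}$ the product $Wb$ is constant, so $\partial_r$ is an affine generator. The normalized ingoing geodesics start with $\dot r=-1/(2W)\le-\frac14$, and $\ddot r\le0$ by (3). Since $r$ decreases along them by at most $\frac12$ in $\mathcal M$, their affine lengths are at most $2$. ∎

*Proof of Theorem 2.* It suffices to treat $d=d_0$, since we may multiply by flat circles. Lift the solution of Theorem 1 by (2). The lift is a smooth vacuum metric, and its data are the product data for $r\ge3$.

Null geodesics orthogonal to the tori project to null geodesics of $e^{-\Sigma}g$. Since $\Sigma$ is bounded, the affine lengths considered above remain bounded.

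The Killing fields $\partial_{x_a}$ extend to the maximal development. Their norms $e^{\lambda_a}$ are bounded away from zero on $\mathcal M\times\mathbb T^d$, so $\Phi$ extends smoothly to a neighborhood of the closure of this set. By (21), $\sum_a\hat g^{-1}(d\Phi_a,d\Phi_a)$ is unbounded over the region $\beta<0$. The maximality argument therefore applies with this function in place of the scalar curvature.

Finally, the sectional curvature of the plane spanned by $\partial_{x_1}$ and $\partial_{x_2}$ is $-e^{\Sigma}g^{-1}(d\lambda_1,d\lambda_2)$. At fixed small $y$, average the matrix $r^2g^{-1}(d\Phi_a,d\Phi_b)$ over $S^2$ and over a period in $\tau$. The result is invariant under the irreducible action of $U(1)\times SO(3)$, so by (21) it is a positive multiple of the identity. Since $(T^2)_{12}\ne0$, the $\tau$-periodic function $r^2g^{-1}(d\lambda_1,d\lambda_2)$ has nonzero mean. This sectional curvature is therefore unbounded as $r\to0$. ∎

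## 7. Conclusion

We have shown that smoothness of asymptotically flat data does not prevent naked singularities, either for free massless scalar fields in dimension 3+1 or for vacuum with compact extra dimensions. For these systems, weak cosmic censorship needs a genericity assumption even in the $C^\infty$ class.

Hidden symmetries enter the construction twice. Combined with spatial rotations, they supply the large parameter $\ell$ and the potential barrier that confines the shell. Combined with the homothety, they supply the parameter $\varepsilon$, which balances the shrinking of the shell against the flux through the barrier.

The result has three limitations. The number $d_0$ comes from a compactness argument and is not estimated. The cases of a single scalar field and of vacuum in dimension 3+1 are not covered. No stability is claimed, so the theorems do not contradict weak cosmic censorship for generic data.
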